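# On shared randomness and quantum messages for total Boolean functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known use of shared randomness in simultaneous communication, the equality test, can be replaced by short quantum messages. We show that this fails for another polynomial identity test. Deciding whether a point lies on a line, with polynomials as coordinates, is a total Boolean function of two $N$-bit inputs. It costs $O(\log N)$ classical bits with shared randomness and $\Omega(\sqrt N)$ qubits without it. The exponent is optimal. A separation of this kind was known for relations but, to our knowledge, for no two-party function, total or partial. One step of the proof resembles the method of clones that Steinberger and Leeb developed for conditional moments given random projections.

## 1 Introduction

### 1.1 Informal summary

Many short communication protocols rest on the ability of two players to examine their inputs at the same random place. Strings are compared in this way, Hamming distances are estimated, and polynomial identities are verified. In the simultaneous message model, Alice and Bob each send a single message to a referee, and this ability becomes a costly resource. Equality of $N$-bit strings takes $O(1)$ bits with shared randomness and $\Theta(\sqrt N)$ bits without it [3, 6, 20].

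Quantum messages can often do the same job. A superposition over all places tests equality with $O(\log N)$ qubits [7]. Yao [22] showed that every $c$-bit protocol with shared randomness can be replaced by one with $2^{O(c)}\log N$ qubits and no shared randomness. This raises the question whether $\mathrm{poly}(c,\log N)$ qubits always suffice.

The answer is negative for relations, that is, for problems with many admissible answers. Gavinsky, Kempe, Regev and de Wolf [11] found a relation that takes $O(\log N)$ bits with shared randomness and $\Omega(N^{1/3})$ qubits without it. Gavinsky, Ito and Wang [10] obtained a separation for a partial function of three or more players. For functions of two players, the particular method of repeated fingerprinting is known to have limits [12], but to our knowledge the question has remained open, even under a promise. Results for relations need not carry over, since functions and relations can behave differently in this model [13].

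We answer the question in the negative for a total Boolean function. Alice holds polynomials $x,y$, Bob holds polynomials $a,b$, and the referee must decide whether $y=ax+b$. With shared randomness, the players evaluate their polynomials at one random place. Without it, they need $\Omega(\sqrt N)$ qubits.

This goes beyond [11] in three respects. First, the problem has a one-bit answer and no promise. Second, the exponent $1/3$ is raised to $1/2$, which no problem of logarithmic public-coin cost can exceed. Third, the bound takes the form of a trade-off between the two messages, and it persists if each player shares entanglement with the referee.

Gavinsky [9] gave a partial function that separates the two models in the opposite direction, so they are incomparable on partial functions. The recent separations for total functions in [17], and for entanglement in [4, 5], concern other pairs of models.

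The remainder of this section explains the approach. Section 2 states the results, and Section 3 contains examples, upper bounds and the extension to entanglement. Section 4 gives the proof, with the algebraic and learning-theoretic lemmas deferred to the appendices.

### 1.2 Outline of results

Regard $p=(x,y)$ as a point and $\ell=(a,b)$ as a line. Let $\mathbf p$ be a random point on a random line $\boldsymbol\ell$, and let $\sigma_\ell$ be the state that Bob sends on input $\ell$. Our main object is the conditional mean

$$\bar\sigma_p=\mathbb E[\sigma_{\boldsymbol\ell}\mid \mathbf p=p]. \tag{1.1}$$

A correct protocol lets the referee test whether $p=p'$ from Alice's message for $p'$ and the state $\bar\sigma_p$. By itself this is no contradiction, because equality is easy with two quantum messages.

We show, however, that (1.1) is essentially classical. If Bob sends $q$ qubits, then $\bar\sigma_p$ is close, on average over $p$, to a state that can be prepared from $O(q+\log N)$ random bits depending on $p$. Equality is hard when one of the two messages is classical [13], and the lower bound follows.

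By duality, the approximation amounts to a bound on the spectrum of another conditional mean,

$$F(\ell)=\mathbb E[M(\mathbf p)\mid\boldsymbol\ell=\ell], \tag{1.2}$$

where $M$ is a bounded matrix-valued function.

A similar problem arises in the work of Steinberger and Leeb [21]. They study matrix-valued conditional moments of a random vector on a fibre of a random projection, and they bound the spectral norm by the trace of a power. That power of a conditional mean is then written as a single expectation over several points drawn independently from the same fibre. These points are their "rotational clones", which extend the twins of Hall and Li [15].

Powers of (1.2) can be written in the same way, with a random line in place of a random fibre. Two or four clones suffice in [21], whereas we need a number proportional to $q$. The new ingredient that controls so many clones is a quantity conserved by each of them on the Fourier side.

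Several other ideas have precedents.

- Our approximation of (1.1) is a matrix-valued relative of the approximation of rectangles by nonnegative juntas [14, 16].
- High powers of an acceptance operator have been used to remove quantum advice [18].
- Our Fourier bookkeeping resembles the compressed oracles of [23].
- The final step follows [1, 13], in the online-learning form of [2].
- The integer analogue of our function belongs to the family studied in [8].

**Remark 1.1.** (i) The error probability $1/3$ used below can be replaced by any constant less than $1/2$, by repetition.

(ii) We write polynomials of degree at most $m$ as binary forms of degree $m$. This does not change the problem. It puts the leading coefficient on the same footing as the values at points of the field.

## 2 Results

Fix an integer $n\ge12$ and a finite field $K$ with $r\ge n^2$ elements, where $r$ is a power of two. The symbol $\log$ refers to base two. We write $\|\cdot\|_1$ for the trace norm and $\preceq$ for the semidefinite order.

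Let $S_m$ be the $(m+1)$-dimensional space of binary forms of degree $m$ over $K$, including zero. Points $p=(x,y)$ and lines $\ell=(a,b)$ both range over $S_n\times S_{2n}$. We identify this set with $\{0,1\}^N$, where $N=(3n+2)\log r$, and define

$$\mathrm{PL}(p,\ell)=1\quad\Longleftrightarrow\quad y=ax+b .$$

Let $\mathbf x,\mathbf a,\mathbf b$ be independent and uniform, and set $\mathbf p=(\mathbf x,\mathbf a\mathbf x+\mathbf b)$ and $\boldsymbol\ell=(\mathbf a,\mathbf b)$. Both $\mathbf p$ and $\boldsymbol\ell$ are uniform, and each is uniform among the objects incident to the other.

A *divisor* is a nonzero binary form, taken up to a constant factor. Two lines are congruent modulo a divisor $\mathfrak d$ if $\mathfrak d$ divides both coordinates of their difference. A *cell of degree $m$* is a congruence class of lines modulo a divisor of degree $m$. Let $\mathcal B_L$ be the set of cells of degree less than $L$.

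There are at most $2r^m$ divisors of degree $m$, and each has at most $r^{2m}$ classes. Hence $|\mathcal B_L|\le r^{3L}$. For a cell $\beta$, put

$$h_\beta(p)=\frac{\mathbb P(\boldsymbol\ell\in\beta\mid\mathbf p=p)}{\mathbb P(\boldsymbol\ell\in\beta)} .$$

This is the density of $\mathbf p$ given $\boldsymbol\ell\in\beta$, relative to the uniform distribution.

Our results refer to the following two conditions.

**(b1)** A family of density matrices $(\sigma_\ell)$ on a finite-dimensional space has *size* $q\ge1$ if there is a density matrix $\tau$ with $\sigma_\ell\preceq2^q\tau$ for all $\ell$.

**(b2)** Two families of density matrices $(\rho_p)$ and $(\sigma_\ell)$ form a *protocol* for $\mathrm{PL}$ if there is a matrix $0\preceq T\preceq I$ such that $\operatorname{tr}T(\rho_p\otimes\sigma_\ell)$ is at least $2/3$ when $\mathrm{PL}(p,\ell)=1$, and at most $1/3$ otherwise.

Messages of $q$ qubits have size $q$, with $\tau=I/2^q$. Condition (b2) is the usual quantum simultaneous message model without shared randomness. Private randomness is absorbed into the states and into $T$.

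**Theorem 2.1.**

(i) *Let $(\sigma_\ell)$ have size $q$, and let $L$ be an integer with $1\le L\le n/8$. Then there are positive semidefinite matrices $\omega_\beta$, $\beta\in\mathcal B_L$, such that*

$$\tilde\sigma_p=\sum_{\beta\in\mathcal B_L}h_\beta(p)\,\omega_\beta \tag{2.1}$$

*satisfies*

$$\mathbb E\,\|\bar\sigma_{\mathbf p}-\tilde\sigma_{\mathbf p}\|_1\;\le\;\frac{27q}{L\log r}+\frac8{\sqrt n}. \tag{2.2}$$

(ii) *If families of sizes $q_A$ and $q_B$ form a protocol for $\mathrm{PL}$, then*

$$q_A\,(q_B+\log r)\;\ge\;10^{-8}N .$$

To interpret part (i), note that the weights $h_\beta(p)\operatorname{tr}\omega_\beta$ sum to one, up to the approximation error at $p$. A player who knows $p$ can draw $\beta$ according to these weights and send its name, using at most $3L\log r$ bits. The receiver then prepares $\omega_\beta/\operatorname{tr}\omega_\beta$, which does not depend on $p$.

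Write $R^{\|,\mathrm{pub}}$ and $R^{\|}$ for classical simultaneous message complexity with and without shared randomness. Write $Q^{\|}$ for the quantum complexity without shared randomness.

**Corollary 2.2.** *For all large $N$ there is a total function $f:\{0,1\}^N\times\{0,1\}^N\to\{0,1\}$ with*

$$R^{\|,\mathrm{pub}}(f)=O(\log N),\qquad \Omega(\sqrt N)\le Q^{\|}(f)\le R^{\|}(f)\le O(\sqrt{N\log N}).$$

*In particular, the factor $2^{O(c)}$ in Yao's simulation cannot be replaced by $2^{o(c)}$, even for total functions.*

*Proof.* Let $r$ be the least power of two with $r\ge n^2$. Take $n$ maximal with $(3n+2)\log r\le N$, and let $f$ be $\mathrm{PL}$, ignoring the unused bits. The lower bound is Theorem 2.1(ii). The upper bounds are proved in Section 3.2. ∎

## 3 Examples and extensions

### 3.1 Examples

Both examples illustrate Theorem 2.1(i). For a form $a$ and $z\in K$, we abbreviate $a(z,1)$ to $a(z)$.

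**Example 3.1.** Let Bob choose a divisor of degree $m$ at random and send it together with the class of $\ell$ modulo that divisor. Then $\bar\sigma_p$ is exactly of the form (2.1), with $L=m+1$. The message has $O(m\log r)$ bits, in agreement with the scale $L\approx q/\log r$ in (2.2).

**Example 3.2.** Let Bob send the fingerprint $r^{-1/2}\sum_{z\in K}|z,a(z),b(z)\rangle$. Given $\mathbf p=(x,y)$, the values $\mathbf a(z)$ are uniform and pairwise independent. The terms of $\bar\sigma_p$ that are off-diagonal in $z$ therefore sum to

$$r^{-2}\sum_{z\ne z'}|u_z\rangle\langle u_{z'}|,\qquad u_z=r^{-1/2}\sum_{\alpha\in K}|z,\alpha,y(z)-\alpha x(z)\rangle .$$

The $u_z$ are orthonormal, so this matrix has trace norm at most $2/r$. The remaining terms describe the classical message $(z,a(z),b(z))$ for a random $z$. Thus the unknown slope destroys the coherence on which fingerprinting relies.

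### 3.2 Sharpness of the bounds

With shared randomness, the players choose a uniform $z\in K$ and send $x(z),y(z)$ and $a(z),b(z)$. The referee checks whether $y(z)=a(z)x(z)+b(z)$. This costs $4\log r$ bits. A nonzero polynomial of degree at most $2n$ has at most $2n$ roots, so the error probability is at most $2n/r\le1/6$.

Without shared randomness, one can use the grid construction of [3, 20]. Arrange $m^2$ elements of $K$ in a square, where $m=\lceil\sqrt{6n}\,\rceil$. Alice sends her values on a random row, and Bob sends his values on a random column. The referee checks the identity at the intersection. The error probability is at most $1/3$, and the cost is $O(\sqrt n\log r)=O(\sqrt{N\log r})$.

The same construction applies to any $c$-bit protocol with shared randomness. By Newman's theorem [19], the shared string may be drawn from a list of $O(N)$ strings, at the price of a constant factor in $c$. Arranging this list in a square gives $R^{\|}=O(c\sqrt N)$ for $c\ge1$. The separation in Corollary 2.2 is therefore the largest possible up to a factor $\log N$. We do not close the gap of $\sqrt{\log N}$ that remains for $\mathrm{PL}$ itself.

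### 3.3 The case of entanglement with the referee

Suppose that each player shares a finite-dimensional entangled state with the referee, and that the two states are independent. Let Bob send a register $C$ of $q$ qubits, and let $R$ be the referee's half of the state shared with Bob.

The joint state $\sigma_\ell$ of $CR$ has a marginal $\tau_R$ that does not depend on $\ell$. Averaging $\sigma_\ell$ over conjugation by the $4^q$ Pauli operators on $C$ gives $2^{-q}I\otimes\tau_R$. One of these operators is the identity, so

$$\sigma_\ell\preceq4^q\,(2^{-q}I\otimes\tau_R).$$

Hence (b1) holds with size $2q$, whatever the dimension of $R$. The same is true for Alice, and Theorem 2.1(ii) again shows that $\Omega(\sqrt N)$ qubits are needed for the function in Corollary 2.2.

## 4 Proof of Theorem 2.1

Sections 4.1–4.5 prove part (i) through a sequence of reductions. Throughout them, $L$ is an integer with $1\le L\le n/8$. Section 4.6 deduces part (ii).

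### 4.1 One crucial bound

Put $s=\tfrac12+2/\sqrt n$. Part (i) rests on the following estimate.

**Proposition 4.1.** *Let $M$ be a function from points to $d\times d$ matrices with $0\preceq M(p)\preceq I$, and define $F$ by (1.2). Suppose that*

$$\mathbb E[F(\boldsymbol\ell)\mid\boldsymbol\ell\in\beta]\preceq\tfrac12I\qquad\text{for all }\beta\in\mathcal B_L. \tag{4.1}$$

*Then, for every density matrix $\tau$ and every integer $t\ge1$,*

$$\big(\mathbb E\operatorname{tr}\tau F(\boldsymbol\ell)^{2t}\big)^{1/2}\le s^t+8\cdot2^{t/2}\,r^{-L/4}. \tag{4.2}$$

We first show how this gives (2.2). Let $\varepsilon=27q/(L\log r)$. We may assume that $\varepsilon<1$, since otherwise the choice $\omega_\beta=0$ works.

The functions of the form (2.1) make up a convex cone in the space of Hermitian-valued functions with norm $\mathbb E\|\cdot\|_1$. The norm of (2.1) is $\sum_\beta\operatorname{tr}\omega_\beta$, so by compactness the distance from $\bar\sigma$ to the cone is attained.

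By the Hahn–Banach theorem, this distance equals $\mathbb E\operatorname{tr}G(\mathbf p)\bar\sigma_{\mathbf p}$ for some function $G$ with $-I\preceq G(p)\preceq I$ that is nonpositive on the cone. The last property means that

$$\mathbb E[h_\beta(\mathbf p)G(\mathbf p)]=\mathbb E[G(\mathbf p)\mid\boldsymbol\ell\in\beta]\preceq0\qquad\text{for all }\beta\in\mathcal B_L .$$

Thus $M=(I+G)/2$ satisfies the assumptions of Proposition 4.1, and the distance equals $2\,\mathbb E\operatorname{tr}\sigma_{\boldsymbol\ell}F(\boldsymbol\ell)-1$.

Take $t=\lceil(q+2)/(2\varepsilon)\rceil$. Then

$$6t+12\le 9q/\varepsilon+18\le27q/\varepsilon=L\log r .$$

The last term in (4.2) is therefore at most $2^{-t}\le s^t$. With $\tau$ as in (b1), Jensen's inequality gives

$$\mathbb E\operatorname{tr}\sigma_{\boldsymbol\ell}F(\boldsymbol\ell)\le\big(\mathbb E\operatorname{tr}\sigma_{\boldsymbol\ell}F(\boldsymbol\ell)^{2t}\big)^{1/2t}\le\big(2^q\cdot4s^{2t}\big)^{1/2t}\le2^\varepsilon s\le(1+\varepsilon)s .$$

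The distance is thus at most $(1+\varepsilon)(1+4/\sqrt n)-1\le\varepsilon+8/\sqrt n$, which is (2.2). It remains to prove Proposition 4.1.

### 4.2 Passing to 'collinear clones'

Let $\mathbf x_1,\dots,\mathbf x_{2t}$ be uniform on $S_n$, independent of each other and of $\boldsymbol\ell$. We call the points $\mathbf p_j=(\mathbf x_j,\mathbf a\mathbf x_j+\mathbf b)$ the *collinear clones*. Given the line, they are independent copies of $\mathbf p$. As in [21], the power of the conditional mean becomes a single expectation:

$$\mathbb E\operatorname{tr}\tau F(\boldsymbol\ell)^{2t}=\mathbb E\operatorname{tr}\tau M(\mathbf p_1)\cdots M(\mathbf p_{2t}). \tag{4.3}$$

We condition on the abscissas of the clones and integrate out the line. Let $\mathcal H$ be the Hilbert space of functions from lines to complex $d\times d$ matrices, with inner product $\langle\phi,\psi\rangle=\mathbb E\operatorname{tr}\phi(\boldsymbol\ell)^*\psi(\boldsymbol\ell)$. A clone with abscissa $x$ acts on $\mathcal H$ through the operator

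$$(\mathcal F_x\psi)(a,b)=M(x,ax+b)\,\psi(a,b).$$

We have $0\preceq\mathcal F_x\preceq I$, and $\mathcal F=\mathbb E\mathcal F_{\mathbf x}$ is multiplication by $F$.

Let $\psi_0$ be the constant function $\tau^{1/2}$, which has norm one, and put $\psi_j=\mathcal F^j\psi_0$. Then (4.3) equals

$$\mathbb E\langle\psi_0,\mathcal F_{\mathbf x_1}\cdots\mathcal F_{\mathbf x_{2t}}\psi_0\rangle=\|\psi_t\|^2 .$$

Our task is now to bound $\|\psi_t\|$ by the right-hand side of (4.2).

### 4.3 Two sufficient conditions

Fix a nontrivial additive character $\mathbf e$ of $K$. A *frequency* is a pair $\gamma=(\xi,\eta)$ of linear functionals on $S_n$ and $S_{2n}$, respectively. The characters

$$\chi_\gamma(a,b)=\mathbf e(\xi(a)+\eta(b))$$

form an orthonormal basis of the scalar functions on lines. We identify a function of $\gamma$ with the corresponding Fourier multiplier on $\mathcal H$.

A functional on $S_m$ is *defined modulo* $\mathfrak d$ if it vanishes on all multiples of $\mathfrak d$ in $S_m$. A frequency is defined modulo $\mathfrak d$ if both of its components are. In that case $\chi_\gamma$ is constant on the cells modulo $\mathfrak d$. The *height* $|\gamma|$ of a frequency, or of a single functional on $S_n$, is the least degree of a divisor modulo which it is defined.

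**Lemma 4.2.** *Let $\gamma$ be a frequency or a functional on $S_n$, with $|\gamma|\le n/2$. There is a unique divisor $\mathfrak c(\gamma)$ of degree $|\gamma|$ modulo which $\gamma$ is defined. It divides every divisor of degree at most $n/2$ modulo which $\gamma$ is defined.*

The proof is in Appendix A. We call $\mathfrak c(\gamma)$ the *conductor* of $\gamma$. For $\deg\mathfrak d<L$, let $\Pi_{\mathfrak d}$ be the orthogonal projection onto the frequencies with conductor $\mathfrak d$. Then $\Pi=\sum_{\deg\mathfrak d<L}\Pi_{\mathfrak d}$ projects onto the frequencies of height less than $L$.

Consider the two conditions

$$\|(I-\Pi)\psi_j\|\le2^{j/2}r^{-L/4}\qquad\text{for all }j\ge0, \tag{4.4}$$

$$\|\Pi\mathcal F\Pi\|\le s. \tag{4.5}$$

Together they give

$$\|\psi_{j+1}\|\le\|\Pi\mathcal F\Pi\psi_j\|+\|(I-\Pi)\psi_j\|+\|(I-\Pi)\psi_{j+1}\|\le s\|\psi_j\|+3\cdot2^{j/2}r^{-L/4}.$$

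If $s\le1$, iteration yields (4.2), because $3\sum_{j<t}2^{j/2}\le8\cdot2^{t/2}$. If $s>1$, then (4.2) is trivial. So Proposition 4.1 follows from (4.4) and (4.5).

### 4.4 A quantity conserved by each clone

For $x\in S_n$ and $\gamma=(\xi,\eta)$, define a functional on $S_n$ by

$$\kappa_x(\gamma)(a)=\xi(a)-\eta(ax).$$

Expanding $M(x,\cdot)$ in characters of $S_{2n}$ gives

$$M(x,ax+b)=\sum_\theta\widehat M_x(\theta)\,\mathbf e\big(\theta(ax)+\theta(b)\big).$$

Hence $\mathcal F_x$ moves the frequency $(\xi,\eta)$ only to frequencies of the form $(\xi+\theta(\cdot\,x),\,\eta+\theta)$. All of these have the same value of $\kappa_x$. Consequently,

$$\mathcal F_x\text{ commutes with every multiplier that is a function of }\kappa_x(\gamma). \tag{4.6}$$

If $\gamma$ is defined modulo $\mathfrak d$, then so is $\kappa_x(\gamma)$. In particular, $|\kappa_x(\gamma)|\le|\gamma|$. The next result shows that a loss of height is unlikely when the abscissa is random.

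**Proposition 4.3.** *Let $\gamma$ be a frequency, and let $\mathbf x$ be uniform on $S_n$.*

(i) *If $|\gamma|\le4L$, then $\mathbb P\big(|\kappa_{\mathbf x}(\gamma)|=|\gamma|-i\big)\le(4L/r)^i$ for every $i\ge0$.*

(ii) *If $|\gamma|>4L$, then $\mathbb P\big(|\kappa_{\mathbf x}(\gamma)|\le L\big)\le r^{-L}$.*

This is proved in Appendix A. Since each clone conserves $\kappa_x$, and $\kappa_x(\gamma)$ usually has the same conductor as $\gamma$, a clone rarely changes the conductor. Both conditions are consequences of this fact.

### 4.5 Verifying the two conditions

*Proof of (4.4).* Put

$$\vartheta=r^{1/4},\qquad\nu(\gamma)=\min\{|\gamma|,L\},\qquad\nu_x(\gamma)=\min\{|\kappa_x(\gamma)|,L\}.$$

Then $0\le\nu-\nu_x\le\min\{|\gamma|-|\kappa_x(\gamma)|,\,L\}$. We claim that

$$\mathbb E\,\vartheta^{2(\nu(\gamma)-\nu_{\mathbf x}(\gamma))}\le2\qquad\text{for every }\gamma. \tag{4.7}$$

If $|\gamma|\le4L$, Proposition 4.3(i) bounds the expectation by $\sum_{i\ge0}(4L/\sqrt r)^i$. This is at most $2$, because $4L\le n/2\le\sqrt r/2$. If $|\gamma|>4L$, Proposition 4.3(ii) bounds it by $1+\vartheta^{2L}r^{-L}\le2$.

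By (4.6), the multiplier $\vartheta^{\nu_x}$ commutes with $\mathcal F_x$. For $\phi,\psi\in\mathcal H$, therefore,

$$|\langle\phi,\vartheta^\nu\mathcal F_x\psi\rangle|=|\langle\vartheta^{\nu-\nu_x}\phi,\mathcal F_x\vartheta^{\nu_x}\psi\rangle|\le\|\vartheta^{\nu-\nu_x}\phi\|\,\|\vartheta^\nu\psi\| .$$

Parseval's identity and (4.7) give $\mathbb E\|\vartheta^{\nu-\nu_{\mathbf x}}\phi\|\le\sqrt2\,\|\phi\|$. Averaging over $x$ and taking the supremum over unit vectors $\phi$, we obtain

$$\|\vartheta^\nu\mathcal F\psi\|\le\sqrt2\,\|\vartheta^\nu\psi\| .$$

The function $\psi_0$ is constant, so $\|\vartheta^\nu\psi_0\|=1$, and hence $\|\vartheta^\nu\psi_j\|\le2^{j/2}$. On the range of $I-\Pi$ we have $\vartheta^\nu=r^{L/4}$. This proves (4.4). ∎

*Proof of (4.5).* Fix a unit vector $\psi$ in the range of $\Pi$. Let

$$\mathcal D_x=\sum_{\deg\mathfrak d<L}\Pi_{\mathfrak d}\mathcal F_x\Pi_{\mathfrak d}$$

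be the part of $\mathcal F_x$ that preserves the conductor. The function $\psi_{\mathfrak d}=\Pi_{\mathfrak d}\psi$ is constant on the cells modulo $\mathfrak d$. Conditioning on the cell and using (4.1), we get

$$\mathbb E\langle\psi,\mathcal D_{\mathbf x}\psi\rangle=\sum_{\mathfrak d}\mathbb E\operatorname{tr}\psi_{\mathfrak d}(\boldsymbol\ell)^*F(\boldsymbol\ell)\psi_{\mathfrak d}(\boldsymbol\ell)\le\tfrac12\sum_{\mathfrak d}\|\psi_{\mathfrak d}\|^2=\tfrac12. \tag{4.8}$$

Let $R_x$ project onto the frequencies with $|\gamma|<L$ and $|\kappa_x(\gamma)|=|\gamma|$. For these, Lemma 4.2 gives $\mathfrak c(\kappa_x(\gamma))=\mathfrak c(\gamma)$. By (4.6), two such frequencies are linked by $\mathcal F_x$ only if they have the same conductor. Thus

$$R_x(\mathcal F_x-\mathcal D_x)R_x=0 .$$

Both $\mathcal F_x$ and $\mathcal D_x$ lie between $0$ and $I$, so their difference has norm at most one. It follows that

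$$|\langle\psi,(\mathcal F_x-\mathcal D_x)\psi\rangle|\le2\,\|\psi-R_x\psi\| .$$

By Parseval's identity and Proposition 4.3(i),

$$\mathbb E\|\psi-R_{\mathbf x}\psi\|^2\le\sum_{i\ge1}(4L/r)^i\le8L/r\le1/n .$$

Together with (4.8), this gives $\langle\psi,\mathcal F\psi\rangle\le\frac12+2/\sqrt n=s$. Since $\Pi\mathcal F\Pi$ is positive semidefinite, (4.5) follows. ∎

Proposition 4.1, and with it Theorem 2.1(i), is now established.

### 4.6 Comparing with a protocol for equality

We use the following form of the learning argument of [1, 2, 13]. A proof is included in Appendix B.

**Lemma 4.4.** *Let $\rho_1,\dots,\rho_J$ be a family of size $q$, and let $0\preceq E_\beta\preceq I$ for $\beta=1,\dots,B$. If $\max_\beta|\operatorname{tr}E_\beta(\rho_i-\rho_j)|>1/4$ for all $i\ne j$, then $J\le(2B+1)^{256q}$.*

Consider a protocol as in Theorem 2.1(ii), and set $L=\lceil5400\,q_B/\log r\rceil$. Then

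$$L\log r\le5400\,q_B+\log r,\qquad N\le4n\log r .$$

If $n<1600^2$ or $L>n/8$, these inequalities already imply the claim. Otherwise, part (i) provides an approximation $\tilde\sigma$ with mean error at most $1/100$. Call a point $p$ *good* if $\|\bar\sigma_p-\tilde\sigma_p\|_1\le1/50$. By Markov's inequality, at least $2^{N-1}$ points are good.

Discard the cells with $\omega_\beta=0$. For the others, define $w_\beta(p)=h_\beta(p)\operatorname{tr}\omega_\beta$, and define $E_\beta$ by

$$\operatorname{tr}E_\beta\rho=\frac{\operatorname{tr}T(\rho\otimes\omega_\beta)}{\operatorname{tr}\omega_\beta}\qquad\text{for all }\rho .$$

Then $0\preceq E_\beta\preceq I$.

Let $p=(x,y)$ and $p'=(x',y')$ be distinct good points. The equation $a(x-x')=y-y'$ has at most one solution $a$. So at most one of the $r^{n+1}$ lines through $p$ also passes through $p'$. Averaging (b2) over the lines through $p$ gives

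$$\operatorname{tr}T\big((\rho_p-\rho_{p'})\otimes\bar\sigma_p\big)\ge\tfrac13-r^{-n-1}.$$

Replacing $\bar\sigma_p$ by $\tilde\sigma_p$ changes the left-hand side by at most $1/25$. Therefore

$$\sum_\beta w_\beta(p)\operatorname{tr}E_\beta(\rho_p-\rho_{p'})\ge0.29,\qquad\sum_\beta w_\beta(p)=\operatorname{tr}\tilde\sigma_p\le1.02 .$$

Hence $\operatorname{tr}E_\beta(\rho_p-\rho_{p'})>1/4$ for some $\beta$. Lemma 4.4 applies to Alice's states at the good points, with $B\le r^{3L}$, and yields

$$N-1\le256\,q_A\log(2r^{3L}+1)\le1024\,q_A\,(5400\,q_B+\log r).$$

This implies $q_A(q_B+\log r)\ge10^{-8}N$ and completes the proof of Theorem 2.1. ∎

## Appendix A: Proofs for Sections 4.3 and 4.4

Write $(\mathfrak d)_m$ for the space of multiples of $\mathfrak d$ in $S_m$. It has codimension $\deg\mathfrak d$ whenever $\deg\mathfrak d\le m$.

**Lemma A.1.** *Over any field, let $\mathfrak d$ and $\mathfrak e$ have greatest common divisor $\mathfrak g$, and suppose that $\deg\mathfrak d+\deg\mathfrak e\le m$. Then $(\mathfrak d)_m+(\mathfrak e)_m=(\mathfrak g)_m$. In particular, a functional on $S_m$ that is defined modulo $\mathfrak d$ and modulo $\mathfrak e$ is defined modulo $\mathfrak g$.*

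*Proof.* The sum is contained in $(\mathfrak g)_m$. The intersection of the two spaces consists of the multiples of $\mathfrak{de}/\mathfrak g$, so it has codimension $\deg\mathfrak d+\deg\mathfrak e-\deg\mathfrak g$. The sum therefore has codimension $\deg\mathfrak g$. ∎

*Proof of Lemma 4.2.* Suppose that $\gamma$ is defined modulo $\mathfrak d$ with $\deg\mathfrak d=|\gamma|$, and modulo $\mathfrak e$ with $\deg\mathfrak e\le n/2$. By Lemma A.1, it is defined modulo their greatest common divisor. Minimality of $\deg\mathfrak d$ forces $\mathfrak d$ to divide $\mathfrak e$. This gives both assertions. ∎

The next lemma is a version of the classical theorem of Sylvester and Kronecker on Hankel forms.

**Lemma A.2.** *Let $\eta$ be a functional on $S_{2n}$, and let $k$ be the rank of the bilinear form $(a,x)\mapsto\eta(ax)$ on $S_n$. If $k\le n$, then $\eta$ is defined modulo a divisor of degree at most $k$.*

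*Proof.* The kernel $\mathcal N=\{x\in S_n:\eta(xS_n)=0\}$ is nonzero and has codimension $k$. Let $\mathfrak g$ be the greatest common divisor of its elements. Since $\mathcal N\subseteq(\mathfrak g)_n$, we have $\deg\mathfrak g\le k$.

The functional $\eta$ vanishes on $\mathcal N\cdot S_n$, so it suffices to show that these products span $(\mathfrak g)_{2n}$. Neither $\mathfrak g$ nor the dimension of this span changes under an extension of the field. We may therefore work over the algebraic closure.

Choose a nonzero $u\in\mathcal N$. For each projective root of $u/\mathfrak g$, the forms $v\in\mathcal N$ such that $v/\mathfrak g$ vanishes there make up a proper subspace. Over an infinite field, some nonzero $v\in\mathcal N$ avoids all these subspaces. Then $\gcd(u,v)=\mathfrak g$, and Lemma A.1 gives $uS_n+vS_n=(\mathfrak g)_{2n}$. ∎

*Proof of Proposition 4.3.* Write $\gamma=(\xi,\eta)$, and recall that $4L\le n/2$.

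(i) Let $\mathfrak d=\mathfrak c(\gamma)$. By Lemma 4.2, the conductor of $\kappa_x(\gamma)$ divides $\mathfrak d$. If $|\kappa_x(\gamma)|=|\gamma|-i$, there is thus a factorization $\mathfrak d=\mathfrak{wu}$ with $\deg\mathfrak u=i$ such that $\kappa_x(\gamma)$ is defined modulo $\mathfrak w$.

There are at most $(4L)^i$ such factorizations. Indeed, $\mathfrak d$ has at most $4L$ irreducible factors, and $\mathfrak u$ is determined by a list of length $i$ in which each of its irreducible factors appears as often as its degree times its multiplicity.

Fix one factorization. Suppose that $\kappa_{x_0}(\gamma)$ and $\kappa_{x_1}(\gamma)$ are both defined modulo $\mathfrak w$, where $v=x_1-x_0\ne0$. Subtracting them shows that $\eta$ vanishes on $v\cdot(\mathfrak w)_n=(v\mathfrak w)_{2n}$. So $\eta$ is defined modulo $v\mathfrak w$ as well as modulo $\mathfrak d$.

The degrees of these two divisors add up to at most $n+8L\le2n$. By Lemma A.1, $\eta$ is defined modulo

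$$\mathfrak d'=\gcd(v\mathfrak w,\mathfrak{wu})=\mathfrak w\gcd(v,\mathfrak u).$$

The same is then true of $\xi=\kappa_{x_0}(\gamma)+\eta(\cdot\,x_0)$. Since $\mathfrak d$ is the conductor of $\gamma$, we conclude that $\mathfrak d'=\mathfrak d$. In other words, $\mathfrak u$ divides $v$.

The admissible $x$ for this factorization therefore lie in one coset of $(\mathfrak u)_n$, which has probability $r^{-i}$. Summing over the factorizations proves (i).

(ii) Let $k$ be the rank in Lemma A.2. Suppose first that $k\le3L$. Then $\eta$ is defined modulo a divisor of degree at most $3L$. If $|\kappa_x(\gamma)|\le L$ held for some $x$, then both $\eta$ and $\xi=\kappa_x(\gamma)+\eta(\cdot\,x)$ would be defined modulo a product of degree at most $4L$. This contradicts $|\gamma|>4L$, so the probability in question is zero.

Now suppose that $k>3L$. The map $x\mapsto\kappa_x(\gamma)$ is affine of rank $k$, so it takes each value with probability at most $r^{-3L-1}$. A functional of height at most $L$ is defined modulo some divisor of degree exactly $L$. There are at most $2r^L$ such divisors, and $r^L$ functionals for each. The probability is thus at most $2r^{2L}r^{-3L-1}\le r^{-L}$. ∎

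## Appendix B: Proof for Section 4.6

*Proof of Lemma 4.4.* Let $\tau$ be as in (b1). All the $\rho_i$ are supported on the range of $\tau$, so we may assume that $\tau$ is invertible. Write $D(\rho\|\pi)=\operatorname{tr}\rho(\ln\rho-\ln\pi)\ge0$. Operator monotonicity of the logarithm gives $D(\rho_i\|\tau)\le q\ln2\le q$.

Fix a member $\rho$ of the family and start from $\pi_0=\tau$. As long as some $E\in\{\pm E_1,\dots,\pm E_B\}$ satisfies $\operatorname{tr}E(\rho-\pi_j)>1/8$, choose one and put

$$\pi_{j+1}=Z_j^{-1}\exp(\ln\pi_j+E/16),$$

where $Z_j$ normalizes the trace.

The Golden–Thompson inequality states that $\operatorname{tr}e^{A+A'}\le\operatorname{tr}e^Ae^{A'}$ for Hermitian $A,A'$. Together with $e^u\le1+u+u^2$ for $|u|\le1$, it gives

$$\ln Z_j\le\ln\operatorname{tr}\pi_je^{E/16}\le\tfrac1{16}\operatorname{tr}\pi_jE+\tfrac1{256}.$$

Consequently,

$$D(\rho\|\pi_{j+1})=D(\rho\|\pi_j)-\tfrac1{16}\operatorname{tr}\rho E+\ln Z_j\le D(\rho\|\pi_j)-\tfrac1{256}.$$

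The procedure therefore stops after at most $256q$ steps. Its final state is determined by the list of chosen matrices $E$, and it agrees with $\rho$ to within $1/8$ on every $E_\beta$. By the separation assumption, distinct members of the family produce distinct lists. There are at most $(2B+1)^{256q}$ lists. ∎
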